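\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\II}{\mathsf I}
\newcommand{\HH}{\mathsf H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\DTC}{DTC}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\title{The Price of Efficiency in Differentially Private Distance Release}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
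We study the release of all shortest-path distances in a public $n$-vertex graph with arbitrary private nonnegative weights, where neighboring inputs differ in one weight by at most one. We give a pure differentially private mechanism with additive error $\min\{h^{1/2},n^{1/4}\}\,n^{o(1)}$ whenever shortest paths have at most $h$ edges. On general graphs this matches the known $\widetilde\Omega(n^{1/4})$ lower bound, and it improves the recent bounds $\widetilde O(n^{1/2})$ for pure privacy and $\widetilde O(n^{1/3})$ for approximate privacy. The mechanism is inefficient, and we show that this is unavoidable. If sparse parities with noise are hard to learn, then for $h=n^\eta$ with any fixed $0<\eta<1/4$, every polynomial-time mechanism has error $\Omega(h)$, even under approximate privacy. Efficiency therefore squares the error for distances, whereas for cuts it costs nothing. The upper bound rests on a multiscale entropy argument, and the lower bound embeds encrypted fingerprinting codes in shortest paths.
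\end{abstract}

\section{Introduction}

The weights of a network are often more sensitive than its shape. A road map is public, but the load on each road is computed from the movements of individual drivers. Sealfon~\cite{Sea16} proposed to protect such weights by differential privacy~\cite{DMNS06} and asked how accurately the distances can then be published. Distances and cuts are the two basic families of statistics in private graph release. For cuts with a constant relative error, Eli\'a\v s et al.~\cite{EKK26} and Liu and Meng~\cite{LM26} have shown that polynomial-time mechanisms reach the information-theoretic optimum. We determine the optimal exponent for distances, and we show that here polynomial time does have a price.

Let $G=(V,E)$ be a public connected undirected graph on $n$ vertices, with private weights $w\in\mathbb R_{\ge0}^E$ and distances $d_w$. As in~\cite{FLZ26}, two weight vectors are \emph{adjacent} if they differ on one edge, by at most one. For integer weights this is the same as $\norm{w-w'}_1\le1$. The error of a released table $\widehat d$ is $\max_{u,v}|\widehat d(u,v)-d_w(u,v)|$. The \emph{hop diameter} is the least $h$ such that every pair is joined by a shortest path with at most $h$ edges.

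Earlier results are listed in Table~\ref{tab}. Independent noise on the weights gives error $\widetilde O(h)$~\cite{Sea16}. If the paths were public, this noise would cancel to $\widetilde O(\sqrt h)$, and the optimal error under approximate privacy would be $\widetilde\Theta(n^{1/4})$~\cite{DGUW23,BDG24}. With private paths it does not cancel, because a shortest path in the noisy graph seeks out the negative noise. The general upper bounds in the table all accept this linear loss on short paths and treat long paths by sampling terminals. Most recently, Fan, Liu, and Zou~\cite{FLZ26} reached $n^{1/3+o(1)}$ under approximate privacy, and Tofighi Mohammadi and Ebrahimi~\cite{TE26} reached $\widetilde O(n^{1/2})$ under pure privacy. Fan, Liu, and Zou single out the gap between $1/4$ and $1/3$ as a key open problem, and they suggest bypassing the linear loss in the number of hops. We show that this loss can be bypassed, but, under a standard assumption, not in polynomial time.

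\begin{table}[t]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Result & Privacy & Running time & Error\\
\midrule
\cite{Sea16} & pure & polynomial & $\widetilde O(h)$\\
\cite{CGK23} & pure & polynomial & $\widetilde O(n^{2/3})$\\
\cite{CGK23,FLL22} & approximate & polynomial & $\widetilde O(n^{1/2})$\\
\cite{FLZ26}$^*$ & approximate & polynomial & $n^{1/3+o(1)}$\\
\cite{TE26} & pure & polynomial & $\widetilde O(n^{1/2})$\\
\cite{TE26} & approximate & polynomial & $\widetilde O(n^{1/3})$\\
Theorem~\ref{thm:main}$^*$ & pure & unrestricted & $\min\{h^{1/2},n^{1/4}\}\,n^{o(1)}$\\
\midrule
Lower bound~\cite{BDG24} & approximate & unrestricted & $\widetilde\Omega(n^{1/4})$\\
Theorem~\ref{thm:lower}$^\dagger$ & approximate & polynomial & $\Omega(h)$ for $h=n^\eta$, $\eta<1/4$\\
\bottomrule
\end{tabular}
\caption{All-pairs distances with unbounded weights, hop diameter $h$, and constant $\eps$. $^*$Single-edge adjacency; the other upper bounds allow any change of $\ell_1$ norm at most one. $^\dagger$Under Assumption~\ref{ass}.}
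\label{tab}
\end{table}

\subsection{Our results}

\begin{theorem}[Distance release]\label{thm:main}
Let $n$ be large, $\emptyset\ne T\subseteq V$, $1\le h\le n$, and $e^{-\sqrt{\log n}}\le\eps\le1$. There is a pure $\eps$-differentially private mechanism with the following guarantee. If every pair in $T\times V$ has a shortest path with at most $h$ edges under $w$, then for every $\beta\in(0,1)$, with probability at least $1-\beta$,
\[
 \max_{s\in T,\,v\in V}|\widehat d(s,v)-d_w(s,v)|
 \le\min\{h,|T|,\sqrt n\}^{1/2}\;n^{O\left(\frac{\log\log\log n}{\log\log n}\right)}
 +O\Bigl(\frac{\log(1/\beta)}\eps\Bigr).
\]
\end{theorem}

Privacy holds on all inputs, whatever their hop diameter. Taking $T=V$ and $h=n$ gives error $n^{1/4+o(1)}$ on every weighted graph. For small constant privacy and failure parameters, the exponent $1/4$ is optimal even under approximate privacy; see~\cite{BDG24} and, for our adjacency, \cite[Appendix~A]{FLZ26}. A single source costs only $n^{o(1)}$.

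Our lower bound uses the following assumption. The best known algorithms for this problem take time $\nu^{\Omega(k)}$~\cite{FGKP09,Val15}.

\begin{assumption}[Sparse parities with noise]\label{ass}
For every $C$ there is a $k$ such that no randomized algorithm running in time $O(\nu^C)$ solves the following problem with probability $2/3$ for all large $\nu$. An unknown $s\in\mathbb F_2^\nu$ has exactly $k$ ones. Given independent samples $(a,\langle a,s\rangle+e)$, with $a$ uniform and $\Pr[e=1]=1/4$, find $s$.
\end{assumption}

\begin{theorem}[Lower bound for efficient mechanisms]\label{thm:lower}
Fix $\eps>0$ and $0<\eta<1/4$. Let $\mathcal M$ be a polynomial-time mechanism that is $(\eps,1/n)$-differentially private on every $n$-vertex graph. Under Assumption~\ref{ass}, there is a constant $c>0$ such that, for infinitely many $n$, some $n$-vertex graph with integer weights at most $n^2$ and hop diameter at most $n^\eta$ makes $\mathcal M$ err by more than $cn^\eta$ with probability greater than $1/10$.
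\end{theorem}

Thus, for $h=n^\eta$, unrestricted mechanisms achieve $h^{1/2+o(1)}$, while independent noise is optimal among efficient mechanisms up to a logarithm. The lower bound places no restriction on the form of the output: it need not be a synthetic graph or a metric.

Two questions remain open. Theorem~\ref{thm:main} does not cover changes that are spread in small fractions over polynomially many edges, which Sealfon's $\ell_1$ model allows for real weights. Also, in terms of $n$ alone, the exponent attainable in polynomial time still lies between $1/4$ and $1/3$.

\subsection{Technical overview}

\paragraph{From packings to privacy.}
The standard obstruction to pure privacy is a packing~\cite{HT10}: more than $e^{\eps R}$ inputs, all within $R$ changes of one input, with well-separated answers. We first show that it is essentially the only obstruction. Our mechanism starts from an accurate but hardly private distribution and smooths it repeatedly by upper envelopes. The absence of packings controls the normalizing constants.

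It remains to rule out packings. A random member $X$ of a packing has entropy $O(R\log n)$ for trivial reasons. We must save a further factor of about $(\log n)/\eps$ while retaining all distances up to the target error.

\paragraph{Correlation pays for bias.}
If the weights of $X$ were independent, each $h$-hop distance would lie within $\widetilde O(\sqrt h)$ of its mean, and no information about $X$ would be needed. Large deviations thus require correlation. We organize the vertices into a tree of blocks and describe each block at many resolutions. When sibling descriptions are merged, we reveal extra information that restores concentration, at a cost proportional to their total correlation. The same correlation is saved by the merge, since information shared by siblings is now stored once. A geometrically weighted sum over the resolutions makes the two effects cancel. It follows that the information decays geometrically as the resolution coarsens.

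\paragraph{Few routes or many witnesses.}
Each merge also loses a factor in accuracy, logarithmic in the number of places where a path may enter a block. A loss of $\log n$ per level would be fatal. We therefore attach to each path a set of \emph{witnesses}, vertices known to lie on nearly shortest routes, and allow the error to grow like a tiny power of their number. If a merge greatly increases this number, a trivial bound suffices. Otherwise a few random witnesses represent all routes, and the loss per level is polynomial in $\log\log n$.

\paragraph{The lower bound.}
We place a small gadget holding a secret key at each point of a grid, and we force designated shortest paths to follow lines. The public edges through which a line enters a gadget encode a ciphertext, and the minimum over these edges decrypts it with constant advantage. Each distance then estimates the mean of $\Theta(h)$ plaintext bits. An unbounded mechanism can recover the keys from the public graph. For an efficient one, each key acts as a record with $\Theta(h^2)$ independent attributes, and fingerprinting forces error $\Omega(h)$.

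\subsection{Comparison with earlier work}

The mechanisms of~\cite{FLZ26,TE26} improve the release of distances among terminals. They are efficient and have error proportional to $1/\eps$ for all $\eps\le1$. Our gain comes from the short paths, and it gives up both properties.

Several tools are borrowed. Upper envelopes of output distributions come from Borgs et al.~\cite{BCSZ18}, and Fitzsimons~\cite{Fit26} used them for linear queries. Decomposing a measure into concentrated parts at a cost bounded by its total or dual total correlation is due to Austin~\cite{Aus18,Aus20}; Lemma~\ref{lem:tree} is a hierarchical variant. Our preprocessing uses multiplicative weights as in~\cite{HR10} and terminal sampling as in~\cite{CGK23,FLL22}. The lower bound follows the traitor-tracing paradigm~\cite{DNR09,Ull13} and uses the fingerprinting lemma~\cite{BSU17}. It also uses the correlation between parities and conjunctions, familiar from agnostic learning~\cite{KK14}, and convex weights in the style of~\cite{CE06}.

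\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:alg} defines the mechanism. Theorem~\ref{thm:main} is proved in Section~\ref{sec:analysis} and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

We use natural logarithms and assume that $n$ is large. Until Section~\ref{sec:lower}, put
\[
 L=\log n,\qquad \ell=\log\log n,\qquad k=\lceil\ell\rceil,\qquad \kappa=1/\ell,\qquad h_*=\min\{h,|T|,\sqrt n\}.
\]

\paragraph{Graphs and metrics.}
For an edge vector $x$ and a path $\pi$, let $x(\pi)=\sum_{e\in\pi}x_e$. Metrics may vanish on distinct points. Given nonnegative upper bounds on the distances of some pairs, the largest metric that obeys them is their shortest-path closure. Every metric on $m$ points has a $(2k-1)$-spanner with $O(m^{1+1/k})$ edges~\cite{ADD93}.

\emph{Ball carving} with $m$ centers draws one radius uniformly from an interval of length $r$ and orders the centers at random. It assigns each point to the first center whose ball contains it, if there is one. A set of diameter $\delta$ is split, or only partly assigned, with probability at most $(\delta/r)(1+\log m)$~\cite{CKR05,FRT04}. Indeed, for the $j$th closest center to be the first to meet the set and to split it, the radius must fall in a given interval of length $\delta$, and this center must precede the $j-1$ closer ones.

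\paragraph{Differential privacy.}
A mechanism $\mathcal M$ is $(\eps,\delta)$-differentially private if $\Pr[\mathcal M(w)\in A]\le e^\eps\Pr[\mathcal M(w')\in A]+\delta$ for all adjacent $w,w'$ and all events $A$. It is pure if $\delta=0$. For inputs joined by $j$ changes, the same inequality holds with parameters $j\eps$ and $je^{j\eps}\delta$.

\paragraph{Information.}
We write $\HH$ for entropy and $\II$ for mutual information. The total correlation and the dual total correlation of a finite random vector $Z=(Z_1,\dots,Z_q)$ are
\[
 \TC(Z)=\sum_j\HH(Z_j)-\HH(Z),\qquad \DTC(Z)=\HH(Z)-\sum_j\HH(Z_j\mid Z_{-j}).
\]
Both are nonnegative, and $\DTC(Z)\le\sum_j\II(Z_j;Z_{-j})\le q\TC(Z)$. Their conditional versions satisfy
\begin{align}
 \TC(Z\mid W)&=\TC(Z)+\II(Z;W)-\textstyle\sum_j\II(Z_j;W),\label{eq:tc}\\
 \DTC(Z\mid W)&=\DTC(Z)-\II(Z;W)+\textstyle\sum_j\II(Z_j;W\mid Z_{-j}).\label{eq:dtc}
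\end{align}
We also use the norm $\norm{\xi}_\psi=\inf\{c>0:\E e^{|\xi|/c}\le2\}$.

\section{The algorithm}\label{sec:alg}

Let $\cX$ be the set of positive weight vectors whose entries are multiples of $1/n$, with the metric $\dist(x,x')=\sum_e\lceil|x_e-x'_e|\rceil$. Let $\cW\subseteq\cX$ consist of those vectors under which every pair in $T\times V$ has a shortest path with at most $2h$ edges. The table $F(x)=(d_x(s,v))_{s\in T,v\in V}$ has $N=|T|n$ entries, and $\norm{F(x)-F(x')}_\infty\le\dist(x,x')$.

The mechanism first rounds $w$ to $\bar w_e=(\lfloor nw_e\rfloor+2)/n$. Adjacent inputs are rounded to points at distance at most one, and each distance $d_w(u,v)$ changes by at most two. If a pair has an $h$-edge shortest path under $w$ and a $j$-edge shortest path under $\bar w$, then $d_w+j/n\le d_{\bar w}\le d_w+2h/n$. Hence the promise of Theorem~\ref{thm:main} gives $\bar w\in\cW$.

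If $\cW$ is empty there is nothing to prove. Otherwise set
\[
 \eps_0=\frac{\eps}{4\cdot8^k},\qquad \vartheta=\Bigl(\frac{32N}\eps\Bigr)^{1/k},\qquad \eps_j=8^j\eps_0,\qquad b_j=8N\vartheta^{-j},
\]
so that $\eps_k=b_k=\eps/4$, $\eps_0\ge e^{-2\sqrt L}$, and $\vartheta=n^{O(\kappa)}$. Algorithm~\ref{alg} builds distributions $p^j_x$ on $\mathbb Z^N$ for all $x\in\cW$. Only its last line looks at the input.

\begin{algorithm}[ht]
\caption{\textsc{ReleaseDistances}$(w)$}\label{alg}
\begin{algorithmic}[1]
\State $p^0_x(y)\propto\exp\bigl(-\tfrac12b_0\norm{y-F(x)}_\infty\bigr)$
\For{$j=1,\dots,k$}
\State $p^j_x(y)\propto\sup_{x'\in\cW}\exp\bigl(-\tfrac12\eps_j\dist(x,x')-\tfrac12b_j\norm{F(x)-F(x')}_\infty\bigr)\,p^{j-1}_{x'}(y)$
\EndFor
\State \Return $y$ drawn with probability proportional to $\sup_{x\in\cW}e^{-\eps\dist(\bar w,x)/2}\,p^k_x(y)$
\end{algorithmic}
\end{algorithm}

The accuracy of the algorithm follows from our main technical result.

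\begin{theorem}[No large packings]\label{thm:packing}
There is an $\alpha=\sqrt{h_*}\,n^{O(\log\ell/\ell)}$ with the following property. Let $x^0\in\cX$ and $R\ge1$. Suppose that all members of $\cF\subseteq\cW$ lie within distance $R$ of $x^0$, and that $\norm{F(x)-F(x')}_\infty>\alpha$ for all distinct $x,x'\in\cF$. Then $|\cF|\le e^{\eps_0R}$.
\end{theorem}

\section{Analysis}\label{sec:analysis}

Section~\ref{sec:mech} analyzes the mechanism, assuming Theorem~\ref{thm:packing}. Sections~\ref{sec:chains} and~\ref{sec:hier} prepare the paths and the blocks. Section~\ref{sec:conc} proves a concentration lemma, and Sections~\ref{sec:desc} and~\ref{sec:dec} use it to describe and decode a random member of a packing. Section~\ref{sec:final} completes both proofs.

\subsection{Privacy and accuracy of the mechanism}\label{sec:mech}

\begin{lemma}\label{lem:mech}
Assume Theorem~\ref{thm:packing}. Algorithm~\ref{alg} is well defined and pure $\eps$-differentially private. If $\bar w\in\cW$, then with probability at least $1-\beta$ its output satisfies
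\[
 \norm{y-F(\bar w)}_\infty=O\Bigl(1+k\vartheta\alpha+\frac{k\log(2/\eps_0)+\log(1/\beta)}{\eps}\Bigr).
\]
\end{lemma}
\begin{proof}
By the triangle inequality, passing from $x$ to $x'$ changes the logarithm of each unnormalized weight by at most half of $\eps_j\dist(x,x')+b_j\norm{F(x)-F(x')}_\infty$. The same then holds for the normalizing constant, provided it is finite. Hence
\begin{equation}\label{eq:smooth}
 p^j_{x'}(y)\le\exp\bigl(\eps_j\dist(x,x')+b_j\norm{F(x)-F(x')}_\infty\bigr)\,p^j_x(y).
\end{equation}
Put $s_j=b_j/4$ and $m_j=s_j^{-1}\log\sup_x\E_{y\sim p^j_x}e^{s_j\norm{y-F(x)}_\infty}$. For $j=0$ the expectation is at most $e^{2N}\sum_ye^{-2\norm{y-F(x)}_1}\le e^{3N}$, so $m_0\le3/2$.

Let $j\ge1$, fix $x$, and let $\tilde p$ be the unnormalized weight in line~3. Its total mass is at least one. Since $s_j\le b_j/2$,
\[
 \tilde p(y)\,e^{s_j\norm{y-F(x)}_\infty}\le\sup_{x'}e^{-4\eps_{j-1}\dist(x,x')}\,p^{j-1}_{x'}(y)\,e^{s_j\norm{y-F(x')}_\infty}.
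\]
For each integer $R\ge0$, take a maximal $\alpha$-separated family among the points of $\cW$ within distance $R$ of $x$. It has at most $e^{\eps_0R}$ members. Every $x'$ at distance $R$ from $x$ is within $2R$ of a member whose table is within $\alpha$ of $F(x')$. Replace $x'$ by that member using~\eqref{eq:smooth}, and sum over members, radii, and $y$. Jensen's inequality and $s_j\le s_{j-1}$ give
\[
 \sum_y\tilde p(y)\,e^{s_j\norm{y-F(x)}_\infty}\le e^{(b_{j-1}+s_j)\alpha+s_jm_{j-1}}\sum_{R\ge0}e^{(\eps_0-2\eps_{j-1})R}.
\]
The last sum is at most $2/\eps_0$. So the normalizing constant is finite, and
\[
 m_j\le m_{j-1}+(4\vartheta+1)\alpha+(16/\eps)\log(2/\eps_0).
\]

Finally, \eqref{eq:smooth} gives $p^k_{x'}\le e^{\eps\dist(x,x')/2}p^k_x$. The weights in the last line are therefore summable, and they equal $p^k_{\bar w}$ when $\bar w\in\cW$. Between adjacent inputs, these weights and their sum each change by a factor of at most $e^{\eps/2}$, which proves privacy. Markov's inequality, with $s_k=\eps/16$, proves accuracy.
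\end{proof}

\subsection{Reducing paths to chains}\label{sec:chains}

Fix $x^0$, $R$, and $\cF$ as in Theorem~\ref{thm:packing}. Every weight and every distance takes at most $2Rn+1$ values on $\cF$. The theorem is thus trivial if $R\ge n^3$, and it is also trivial if $2R\le\alpha$. We assume that neither holds, so each of these quantities takes at most $n^5$ values. Put
\[
 \Delta=L^4n^\kappa/\eps_0,\qquad \Delta'=(2k+4)\Delta,\qquad \theta_*=L^4h_*/\eps_0 .
\]

\begin{lemma}[Chains]\label{lem:chains}
There is $\cF'\subseteq\cF$ with $|\cF'|\ge e^{-\eps_0R/4}|\cF|$ such that the metric $\rho=\max_{x\in\cF'}d_x$ has the following properties for every $x\in\cF'$.
\begin{enumerate}
\item[(a)] $\rho\le2k\,d_x+4\Delta$.
\item[(b)] Each pair in $T\times V$ has a shortest path under $x$ with $O(\theta_*)$ marked vertices, including both ends, such that consecutive marked vertices $u,u'$ satisfy $\rho(u,u')\le d_x(u,u')+\Delta'$. Moreover, any two consecutive subpaths between marked vertices have total length greater than $\Delta$.
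\end{enumerate}
\end{lemma}

We call the marked path a \emph{chain}, its marked vertices \emph{checkpoints}, and the subpaths between them \emph{steps}.

\begin{proof}
We attach to each $x$ a record of $O(\eps_0R/L^2)$ items, each from a fixed set of size $n^{O(1)}$, and we let $\cF'$ be a largest class with a common record. The record has three parts.

\emph{Increases.} Let $z=(x-x^0)_+$, and start with $m_e=R/|E|$. While the canonical shortest path $\pi$ of some pair under $x^0+2m$ has $z(\pi)>2m(\pi)+\Delta$, record the pair and double $m$ on $\pi$. The nonnegative potential $\sum_e[z_e\log(z_e/m_e)-z_e+m_e]$ starts at $O(RL)$ and drops by $z(\pi)\log2-m(\pi)\ge\Delta/2$ in each update. So there are $O(RL/\Delta)$ updates. The potential is always at least $\norm m_1/2-R\log2$, so $\norm m_1=O(RL)$.

The record determines the final $m$, and every member of the class has distances at most $d_{x^0+2m}+\Delta$. Put $\mu=|x-x^0|+2m$, so that $\norm\mu_1=O(RL)$. Then every $u$--$v$ path $\pi$ satisfies
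\begin{equation}\label{eq:mass}
 \rho(u,v)\le x(\pi)+\mu(\pi)+\Delta .
\end{equation}
Fix one shortest path under $x$ for each pair, using at most $2h$ edges for pairs in $T\times V$. By greedy rounding of the fractional cover $\min\{1,\mu/\theta\}$, for each $\theta>0$ there is a set $E_\theta$ of $O(RL^2/\theta)$ edges that meets every subpath of these paths with $\mu$-mass at least $\theta$.

\emph{A spanner.} Record $E_\Delta$ with its weights. Also record a $(2k-1)$-spanner of $d_x$ on the endpoints of these edges, with its exact lengths. This takes $O(RL^2n^\kappa/\Delta)$ items. On a fixed path, use the spanner between the first and last such endpoints and~\eqref{eq:mass} on the rest. This proves (a). It also shows that every single edge $uv$ of a fixed path has $\rho(u,v)\le d_x(u,v)+2\Delta$.

\emph{Long paths.} We distinguish four cases.
\begin{itemize}
\item If $h_*=h$, record nothing.
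\item If $h_*=|T|$, record the distances from $T$ to the endpoints of $E_{\theta_*}$.
\item If $h_*=\sqrt n$ and $R<n$, record all distances among the endpoints of $E_{\theta_*}$.
\item If $h_*=\sqrt n$ and $R\ge n$, record all distances among $O(nL/\theta_*)$ vertices that meet every subpath with at least $\theta_*$ edges.
\end{itemize}
Each case uses $O(\eps_0R/L^2)$ items. Every fixed path for $T\times V$ now consists of at most one subpath of recorded length and at most two subpaths with at most $\theta_*$ edges or with $\mu$-mass at most $\theta_*$. Split the latter greedily into $O(\theta_*)$ steps, each a single edge or of $\mu$-mass at most one. On every step, $\rho$ exceeds $d_x$ by at most $2\Delta$. Finally, merge two consecutive steps whenever their total length is at most $\Delta$. By (a), the excess on a merged step is at most $\Delta'$.
\end{proof}

\subsection{A hierarchy of blocks}\label{sec:hier}

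Put $\gamma=\lfloor\ell/8\rfloor$ and $q=5^\gamma\le L^{1/4}$. Let $D=O(L/\ell)$ be the least multiple of $k$ with $2^{\gamma D}\ge n$. A \emph{hierarchy} gives, at each level $0\le i\le D$, a partition of $V$ into \emph{cells} and a coarser partition into \emph{blocks}. Each of the two refines its counterpart at level $i+1$. Level-$0$ cells are singletons, $V$ is the only level-$D$ cell, and each block has at most $q$ child blocks.

A \emph{segment} $P$ is a nonempty run of $|P|$ consecutive checkpoints of a chain. It \emph{lies in} a cell if the whole path between its ends does. If $P$ lies in a level-$i$ cell, its \emph{pieces} are its maximal subsegments that lie in level-$(i-1)$ cells. They partition the checkpoints of $P$, and consecutive pieces are joined by single steps. Define the \emph{cost} by $c_0=1$ and
\[
 c_i(P)^2=\sum_{\text{child blocks }B}\Bigl(\sum_{\text{pieces }J\text{ of }P\text{ in }B}c_{i-1}(J)\Bigr)^2 .
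\]
Then $1\le c_i(P)\le|P|$, and $\sum_Jc_{i-1}(J)\le\sqrt q\,c_i(P)$ by Cauchy--Schwarz. If $P$ is split into subsegments $P_1,P_2,\dots$, then
\begin{equation}\label{eq:super}
 \sum_jc_i(P_j)^2\le c_i(P)^2 .
\end{equation}
Indeed, the pieces of $P_j$ are the nonempty sets $J\cap P_j$, so~\eqref{eq:super} follows by induction from the triangle inequality in $\ell_2$. In particular, the cost is monotone under inclusion and $|P|\le c_i(P)^2$.

\begin{lemma}[Cheap hierarchies]\label{lem:hier}
There is a random hierarchy, depending only on $\rho$, such that every chain $P$ of every $x\in\cF'$ has $\E\,c_D(P)^2\le|P|\,n^\kappa\,O(\ell^4)^D$.
\end{lemma}
\begin{proof}
We first describe one round of splitting a set $C$ with $|C|\ge2$. Balls are taken in $(C,\rho)$. Let $r>0$ be the least radius such that some ball $B(o,r)$ has more than $|C|/2$ points. Call $v$ \emph{heavy} if $|B(v,r/8)|\ge e^{-\ell^2}|C|$.
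\begin{enumerate}
\item Draw $r'\in[r,2r]$ uniformly. The complement of $B(o,r')$ is one part.
\item Take a maximal set of heavy points at mutual distances greater than $r/4$. It has at most $e^{\ell^2}$ members. Carve $B(o,r')$ around these centers with a radius from $[r/4,r/2]$. This assigns every heavy point of $B(o,r')$, and each cluster has at most $|C|/2$ points. Merge the clusters greedily into at most three parts of size at most $|C|/2$.
\item Carve the remaining points, using all of them as centers and a radius from $[r/16,r/8]$. The resulting \emph{dust} parts have fewer than $e^{-\ell^2}|C|$ points each.
\end{enumerate}
Give the at most four parts from items 1 and 2 distinct colors, and give all dust parts a fifth color.

Only a step that meets $B(o,2r)$ can be split. Apart from the first and the last, all such steps of a chain lie between two vertices at $d_x$-distance at most $4r$. So their total length is at most $4r$, and there are at most $8r/\Delta+1$ of them. By Lemma~\ref{lem:chains}(a), their $\rho$-diameters $\delta$ satisfy $\sum\min\{1,\delta/r\}=O(\ell)$. The expected number of steps in $C$ that are split is therefore $O(\ell^3)$ in items 1 and 2, and $O(\ell L)$ in item 3.

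To pass from level $i$ to level $i-1$, apply $\gamma$ rounds to each cell, recursively on the parts. Singletons and dust parts are not split again during these rounds and receive a default color. Cell sizes drop by a factor of $2^\gamma$ or reach one. Within a block, new cells with the same sequence of colors form a child block, so there are at most $q$ children.

For a checkpoint $v$, consider the maximal segment around $v$ that lies in a level-$i$ cell. Let $n_i(v)$ be the size of this cell, and let $\mu_i(v)$ be the number of pieces of this segment in the child block of $v$. Cauchy--Schwarz at every level gives $c_D(P)^2\le\sum_v\prod_i\mu_i(v)$.

Two cells with the same parent cell share a block only if they are dust from the same split. Hence $\mu_i(v)$ is at most one plus the number of steps split by items 1 and 2 in the successive parts containing $v$. If $v$ falls into dust, we must add the steps split by item 3, but then $(n_{i-1}(v)/n_i(v))^\kappa\le1/L$. Conditionally on the higher levels,
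\[
 \E\bigl[\mu_i(v)\,(n_{i-1}(v)/n_i(v))^\kappa\bigr]\le1+\gamma\,O(\ell^3)+\gamma\,O(\ell L)/L=O(\ell^4).
\]
Multiplying over the levels proves the lemma, because the size ratios telescope to $1/n$.
\end{proof}

\subsection{Concentration on a tree}\label{sec:conc}

Let $Z$ be a finite random vector indexed by the leaves of a rooted tree. All leaves have depth $k$, and each node has at most $q$ children. Write $Z_B$ for the coordinates below a node $B$.

A \emph{circuit of width $m$} assigns to each node $B$ at most $m$ \emph{gates}. A gate $g$ is a real function of $Z_B$ with a \emph{scale} $a(g)>0$. At a leaf, $g$ takes values in an interval of length $a(g)$. At an inner node, $g$ is the minimum of finitely many \emph{terms}. A term is a constant plus a sum of gates of the children, with repetitions allowed. If $a_j$ is the total scale of its summands from child $j$, we require
\begin{equation}\label{eq:term}
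 \sum_ja_j^2\le a(g)^2 .
\end{equation}

\begin{lemma}[Buying concentration]\label{lem:tree}
There is a finite random variable $W$, generated from $Z$, with $\II(Z;W)\le2qk\TC(Z)$ and the following property. For every gate $g$ of every circuit of width $m$, some function $\widehat g$ of $W$ satisfies
\[
 \norm{g-\widehat g}_\psi\le\Gamma^ka(g),\qquad\text{where }\Gamma=12\log(2mq)+k+1 .
\]
\end{lemma}
\begin{proof}
Twice we will choose $W$ to minimize $\II(Z;W)$ plus the average of a continuous function of the posterior. By Carath\'eodory's theorem, a finite minimizer exists. No posterior of the minimizer can be improved by revealing a further variable $W'$.

\emph{Step 1: independent tails.} Let $\TC_i$ be the total correlation among the vectors $Z_B$ at height $i$. Then $\TC_i\le\TC_0=\TC$. Choose $W_0$ to minimize $\II(Z;W_0)+\sum_{i<k}\TC_i(Z\mid W_0)$. Comparison with a constant gives
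\begin{equation}\label{eq:w0}
 \II(Z;W_0)+\TC(Z\mid W_0)\le k\TC(Z).
\end{equation}
From now on, condition on $W_0$. By optimality and~\eqref{eq:tc}, every $W'$ satisfies $\sum_B\II(Z_B;W')\le(k+1)\II(Z;W')$, where $B$ ranges over the nodes of any one height below the root.

Let $f>0$ have $\E f=1$, and take $W'$ to be Bernoulli with mean $\theta f(Z)$. Divide by $\theta$ and let $\theta\to0$. This gives $\sum_BK_B\le(k+1)K$, where $K$ is the relative entropy of the law tilted by $f$ from the original law, and $K_B$ is that of its marginal on $Z_B$. Now take $f$ proportional to $\prod_Bf_B(Z_B)^{1/(k+1)}$, with positive $f_B$. Since $\E[f\log f_B]\le K_B+\log\E f_B$, we obtain, as in~\cite{CC09},
\begin{equation}\label{eq:bl}
 \E\prod_Bf_B^{1/(k+1)}\le\prod_B(\E f_B)^{1/(k+1)} .
\end{equation}
By Jensen's inequality, \eqref{eq:bl} remains true if each $f_B$ also uses its own independent randomness.

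\emph{Step 2: an Efron--Stein inequality.} Process the inner nodes from the bottom up. At a node $B$, let $Z_j$ be the vector below child $j$, and let $V_j$ collect the variables already revealed in the subtree of that child. Given $\mathbf V=(V_j)_j$, generate $W_B$ from $Z_B$ with fresh randomness so as to minimize $\II(Z_B;W_B)+2\DTC((Z_j)_j\mid W_B)$.

Each $V_j$ is generated from $Z_j$ alone, so~\eqref{eq:tc} shows that conditioning on $\mathbf V$ does not increase $\TC((Z_j)_j)$. Thus $\II(Z_B;W_B\mid\mathbf V)\le2q\TC((Z_j)_j)$. These total correlations sum over $B$ to $\TC(Z)$. The chain rule and~\eqref{eq:w0} now bound the information in $W=(W_0,(W_B)_B)$ as claimed.

By optimality and~\eqref{eq:dtc}, each posterior given $(\mathbf V,W_B)$ satisfies $\II(Z_B;W')\le2\sum_j\II(Z_j;W'\mid Z_{-j})$. Take $W'$ to be Bernoulli with mean $1/2+\theta f(Z_B)$ and compare the terms of order $\theta^2$. For every $f$ we get
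\begin{equation}\label{eq:es}
 \Var f\le2\sum_j\E\Var(f\mid Z_{-j}).
\end{equation}

We derive tail bounds as in~\cite{BL97}. Suppose that at each point, changing coordinate $j$ raises a function $\tilde g$ by at most $a'_j\ge0$, where the $a'_j$ may depend on the point and $\sum_ja_j'^2\le a'^2$. Apply~\eqref{eq:es} to $f=e^{s\tilde g/2}$ with $|s|a'\le1/3$. By exchangeability it suffices to count the resamplings that raise $\tilde g$, which gives $\Var f\le s^2a'^2\,\E f^2$. So $\phi(s)=\E e^{s(\tilde g-\E\tilde g)}$ satisfies $\phi(s)\le\phi(s/2)^2/(1-s^2a'^2)$. Iteration yields $\phi(\pm1/(3a'))\le e^{1/4}$, and hence
\begin{equation}\label{eq:tail}
 \norm{\tilde g-\E\tilde g}_\psi\le6a' .
\end{equation}

\emph{Step 3: induction.} We show that a gate $g$ at height $i$ has an estimate $\widehat g$, determined by the variables revealed in its subtree, with $\norm{g-\widehat g}_\psi\le\Gamma^ia(g)$. At a leaf, take the midpoint of the interval.

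For $i\ge1$, let $\xi_j$ be the maximum of $|g'-\widehat g'|/(\Gamma^{i-1}a(g'))$ over the gates $g'$ of child $j$. Then $\E e^{\xi_j}\le2m$. Put $v=\log(2mq)$. Let $\tilde g$ be $g$ evaluated after clipping each input $g'$ to within $v\Gamma^{i-1}a(g')$ of $\widehat g'$, and let $\widehat g=\E[\tilde g\mid\mathbf V,W_B]$. At each point, apply~\eqref{eq:term} to a term that attains the minimum. This shows that~\eqref{eq:tail} holds, given $(\mathbf V,W_B)$, with $a'=2v\Gamma^{i-1}a(g)$.

Furthermore, $|g-\tilde g|\le\Gamma^{i-1}a(g)\sum_j(\xi_j-v)_+$ and $\E e^{(\xi_j-v)_+}\le1+1/q$. So~\eqref{eq:bl} gives $\norm{g-\tilde g}_\psi\le(k+1)\Gamma^{i-1}a(g)$. Adding the two bounds completes the induction.
\end{proof}

\subsection{Descriptions and their information}\label{sec:desc}

Fix a hierarchy, let $X$ be uniform on $\cF'$, and let $X_B$ list its weights on the edges inside a block $B$. \emph{Stage $\sigma$} means level $\sigma k$. Put
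\[
 Q=q^k=e^{\Theta(\ell^2)},\qquad A=2qk,\qquad t_*=A\lceil\log_2(L^5/\eps_0)\rceil=O(L^{3/4}\ell).
\]
Each block $B$ of each stage gets descriptions $Y^0_B,\dots,Y^{t_*}_B$. They are generated from $X_B$, and each determines the next. At stage $0$, they are constant for $t\ge1$.

At a later stage, let $B_1,B_2,\dots$ be the blocks of the previous stage inside $B$. They are the leaves of a tree of depth $k$. Write $\mathbf Y^t=(Y^t_{B_j})_j$. For each $t\ge1$, apply Lemma~\ref{lem:tree} to the conditional law of $\mathbf Y^{t-1}$ given $\mathbf Y^t$, and generate its variable $W^t$ with fresh randomness. Set
\[
 Y_B^t=(\mathbf Y^t,W^t,\dots,W^{t_*}).
\]
At every stage, $Y^0_B=(X_B,Y^1_B)$.

\begin{lemma}[Information]\label{lem:info}
$\II(X;Y_V^{t_*})=O(\eps_0R/L^2)$.
\end{lemma}
\begin{proof}
Put $\Theta_t=\TC(\mathbf Y^t)$. The descriptions of different sub-blocks are independent given $X$, so $\II(X;\mathbf Y^t)=\sum_j\II(X;Y^t_{B_j})-\Theta_t$. Because the descriptions are nested,
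\[
 \TC(\mathbf Y^{t-1}\mid\mathbf Y^t)\le\sum_j\HH(Y_{B_j}^{t-1}\mid Y^t_{B_j})-\HH(\mathbf Y^{t-1}\mid\mathbf Y^t)=\Theta_{t-1}-\Theta_t .
\]
The variables $W^{t+1},\dots,W^{t_*}$ are generated from $\mathbf Y^t$ and add no information. Therefore
\[
 \II(X;Y^t_B)\le\sum_j\II(X;Y^t_{B_j})+A\Theta_{t-1}-(A+1)\Theta_t .
\]
Let $\Phi_B=\sum_{t=1}^{t_*}(1+1/A)^t\,\II(X;Y_B^t)$. With these weights the correlation terms telescope, and
\[
 \Phi_B\le\sum_j\Phi_{B_j}+(A+1)\Theta_0\le\sum_j\Phi_{B_j}+(A+1)\sum_j\HH(X_{B_j}).
\]
At most $R$ weights of $X$ differ from those of $x^0$, and each takes at most $n^5$ values. Hence $\sum_e\HH(X_e)=O(RL)$. Summing over the at most $L$ stages gives $\Phi_V=O(AL^2R)=O(L^3R)$. Finally, $(1+1/A)^{t_*}\ge L^5/\eps_0$.
\end{proof}

\subsection{Decoding the distances}\label{sec:dec}

Put $M=Q^{4/\kappa}$, and let $\Gamma=O(\ell^3)$ be the factor in Lemma~\ref{lem:tree} for width $M^5$. Set
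\[
 \Lambda=L^4(2\Gamma)^k,\qquad \lambda_t=\Delta'Q^{6t}.
\]
Each block has an independent \emph{seed}, a uniformly random ordering of $V$. From $Y_B^t$ and the seeds we compute a metric $U_B^t$ on $V$, always with $U^0_B\le\dots\le U_B^{t_*}\le\rho$. At stage $0$, all these metrics equal $\rho$. At stage $\sigma\ge1$, let $\bar U^t$ be the largest metric below every $U^t_{B_j}$.

For $t\ge1$, a \emph{test} consists of vertices $u,v$, a number $\varphi=\lambda_t\Lambda^{\sigma-1}s^\kappa$ with $s\in[n]$, and a set of the form
\[
 S=\bigcap_{t'\ge t}\bigl\{y:\bar U^{t'}(u,y)+\bar U^{t'}(y,v)\le z_{t'}\bigr\},\qquad z_{t'}\in\mathbb R .
\]
Each set in the intersection has at most $n+1$ possibilities, so there are $e^{O(L^2)}$ tests. They are determined by $\mathbf Y^t$ and the seeds.

The \emph{hubs} of the test are $u$, $v$, and the first $\lceil M^2L^2\rceil$ members of $S$ in the seed of $B$, or all members if there are fewer. Its circuit lives on the tree between $B$ and the $B_j$. Each node has one gate for each ordered pair of hubs $y,y'$ and each scale $a=2^p\varphi$ with integer $0\le p\le3L$. The width is at most $M^5$. At a leaf $B_j$, the gate is
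\[
 \max\bigl\{U_{B_j}^{t-1}(y,y'),\;U^t_{B_j}(y,y')-a\bigr\},
\]
which has range at most $a$ once $\mathbf Y^t$ and the seeds are fixed. At an inner node, the gate is the minimum of
\[
 \bar U^t(y,y_1)+g_1+\bar U^t(y_1',y_2)+g_2+\dots+g_r+\bar U^t(y_r',y')
\]
over all sequences of child gates $g_i$, with hubs $y_i,y_i'$, that satisfy~\eqref{eq:term}. The empty sequence contributes $\bar U^t(y,y')$.

Define $U^t_B$ for $t=t_*,\dots,1$ as the largest metric below $\bar U^t$, and below $U^{t+1}_B$ if $t<t_*$, such that
\[
 U_B^t(u,v)\le\bigl(\widehat g+L^3\Gamma^ka(g)\bigr)_+
\]
for every test and each of its root gates $g$ with hubs $u,v$. Here $\widehat g$ is the estimate from Lemma~\ref{lem:tree}. Let $U_B^0$ be the largest metric below $U^1_B$ and below the weights $X_B$.

In the next lemma, $d=d_X$, segments belong to the chains of $X$, and $c(P)$ is the cost at the stage in question.

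\begin{lemma}[Decoding]\label{lem:dec}
With probability at least $1-1/n$, the following holds for every block $B$ of every stage $\sigma$. All $U^t_B\ge d$. If a segment $P$ with ends $u,v$ lies in a stage-$\sigma$ cell of $B$, then $U^0_B(u,v)=d(u,v)$. Moreover, there are nonempty witness sets $S_1(P)\subseteq\dots\subseteq S_{t_*}(P)$ such that, with $\tau_t(P)=\lambda_t\Lambda^\sigma c(P)|S_t(P)|^\kappa$,
\begin{align}
 U^t_B(u,v)&\le d(u,v)+\tau_t(P),\label{eq:acc}\\
 U^t_B(u,y)+U^t_B(y,v)&\le d(u,v)+Q\,\tau_t(P)\qquad\text{for all }y\in S_t(P).\label{eq:wit}
\end{align}
\end{lemma}
\begin{proof}
\emph{Witness sets and good events.} At stage $0$, a segment is a single checkpoint $u$, and we take $S_t(P)=\{u\}$. At stage $\sigma\ge1$, the word \emph{piece} refers to a maximal subsegment of $P$ in a stage-$(\sigma-1)$ cell. Subsegments of pieces are always regarded at stage $\sigma-1$. Let $s_t$ be the maximum of $|S_t(P')|$ over all subsegments $P'$ of pieces of $P$. Put $\varphi_t=\lambda_t\Lambda^{\sigma-1}s_t^\kappa$ and
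\[
 S_t(P)=\bigl\{y:\bar U^{t'}(u,y)+\bar U^{t'}(y,v)\le d(u,v)+2Q\varphi_{t'}c(P)\text{ for all }t'\ge t\bigr\}.
\]
These sets are nested, have the form allowed in a test, and do not depend on the seed of $B$.

We assume two events. First, $|g-\widehat g|\le L^3\Gamma^ka(g)$ for all root gates of all tests. By Lemma~\ref{lem:tree}, this fails with probability at most $e^{O(L^2)-L^3}$. Second, whenever $S_t(P')\subseteq S_t(P)$ and $|S_t(P')|\ge|S_t(P)|/M^2$, the set $S_t(P')$ contains a hub of the tests with set $S_t(P)$. There are $n^{O(1)}$ such conditions, and each fails with probability at most $e^{-L^2}$.

We now argue by induction on $\sigma$, the case $\sigma=0$ being clear. Every gate is at least the true distance between its hubs, by induction and the triangle inequality. So all constraints hold for $d$, and $U_B^t\ge d$. The statement about $U^0_B$ follows, since the path of $P$ lies in $B$.

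\emph{A crude bound.} The \emph{excess} of a route is its estimated length minus the true distance between its ends. Under $\bar U^t$, a subsegment $P'$ of a piece has excess at most $\varphi_tc(P')$, and a step has excess at most $\Delta'\le\varphi_t$. The pieces $J$ satisfy $\sum_Jc(J)\le\sqrt Q\,c(P)$, which also bounds their number. Therefore
\begin{equation}\label{eq:crude}
 \bar U^t(u,v)\le d(u,v)+2\sqrt Q\,\varphi_tc(P).
\end{equation}
If $y\in S_t(P')$, then $y\in S_{t'}(P')$ for all $t'\ge t$. Route $P'$ through $y$ by~\eqref{eq:wit} and treat the rest of $P$ as above. The excess under $\bar U^{t'}$ is at most $(Q+2\sqrt Q+4)\varphi_{t'}c(P)$, so $S_t(P')\subseteq S_t(P)$. Hence $|S_t(P)|\ge s_t$ and $\tau_t(P)\ge\Lambda\varphi_tc(P)$, which gives~\eqref{eq:wit}.

If $|S_t(P)|\ge Ms_t$, then $\tau_t(P)\ge Q^4\varphi_tc(P)$, and~\eqref{eq:crude} gives~\eqref{eq:acc}. So assume that $|S_t(P)|<Ms_t$. Write $\varphi=\varphi_t$, and consider the test $(u,v,\varphi,S_t(P))$.

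\emph{One piece.} Let $J$ be a piece in $B_j$ with ends $u_J,v_J$, and put $\omega_J=\varphi c(J)/Q$. We claim that one of two alternatives holds. Either $J$ has excess at most $5\omega_J$ under $\bar U^t$, or there are hubs $y,y'$ such that every gate $g$ of $B_j$ with these hubs and scale at least $2\varphi c(J)$ satisfies
\begin{equation}\label{eq:piece}
 \bar U^t(u_J,y)+g+\bar U^t(y',v_J)\le d(u_J,v_J)+5\omega_J .
\end{equation}

If $c(J)\le Q^2$, then $J$ has at most $Q^4$ steps, so its excess is at most $Q^4\Delta'\le\omega_J$. Otherwise, split $J$ greedily into maximal subsegments of cost at most $c(J)/Q^2$. By~\eqref{eq:super} there are at most $3Q^4$ of them, and the steps between them have total excess at most $\omega_J$.

Call such a subsegment $P'$ \emph{rich} if $|S_t(P')|\ge s_t/M$. Since $M^\kappa=Q^4$, those that are not rich have total excess at most $3Q^4\cdot\varphi c(J)Q^{-6}\le\omega_J$. A rich one has a hub among its witnesses, and by~\eqref{eq:wit} it can be routed through this hub with excess at most $\omega_J$. If at most one subsegment is rich, the first alternative holds.

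Otherwise, let $y$ and $y'$ be such hubs for the first and last rich subsegments. Let $J^\circ$ run from the end of the former to the start of the latter. Since $U_{B_j}^{t-1}\le U^t_{B_j}$, for $t'\in\{t-1,t\}$ we have
\[
 d(u_J,v_J)\le\bar U^t(u_J,y)+U^{t'}_{B_j}(y,y')+\bar U^t(y',v_J)\le d(u_J,v_J)+4\omega_J+\tau_{t'}(J^\circ),
\]
where $\tau_0=0$. We know that $\tau_t(J^\circ)\le\varphi c(J)$. Because the witness sets are nested, $\tau_{t-1}(J^\circ)\le\varphi c(J)/Q^6\le\omega_J$. It follows that $U^t_{B_j}(y,y')-U^{t-1}_{B_j}(y,y')\le2\varphi c(J)$. So $g=U^{t-1}_{B_j}(y,y')$, and~\eqref{eq:piece} holds.

\emph{Assembling the pieces.} Call the pieces in the second alternative \emph{active}. Consider a maximal subsegment $P'$ of $P$ that lies in a cell $i$ levels above stage $\sigma-1$ and contains an active piece. Assign to it the gate of its block whose hubs are the first and last hubs of its active pieces. Choose the least scale that is at least $2^{i+1}\varphi$ times the cost of $P'$ at its own level. This scale exceeds its target by a factor less than two. By the definition of cost, the gates assigned one level lower therefore satisfy~\eqref{eq:term} and form a term of this gate. At the root, use the hubs $u,v$ instead.

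We obtain a root gate $g$ with $a(g)\le2^{k+2}\varphi c(P)$. It is at most the sum of the leaf gates of the active pieces and the $\bar U^t$-distances that link them to one another and to $u,v$. By the claim, and since $\Delta'\le\omega_J$,
\[
 g\le d(u,v)+\sum_J6\omega_J\le d(u,v)+\varphi c(P).
\]
Consequently $U^t_B(u,v)\le g+2L^3\Gamma^ka(g)\le d(u,v)+\Lambda\varphi c(P)$, which proves~\eqref{eq:acc}.
\end{proof}

\subsection{Proof of the upper bound}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
Let $\Xi^2=O(\theta_*)\,n^\kappa\,O(\ell^4)^D$ bound the expectation in Lemma~\ref{lem:hier} for all chains. Draw $\lceil4L\rceil$ independent hierarchies. A given chain has cost greater than $2\Xi$ in all of them with probability at most $n^{-5}$. We can thus fix the hierarchies so that, with probability $1-o(1)$ over $X$, every chain of $X$ has cost at most $2\Xi$ in one of them.

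Generate the descriptions independently for each hierarchy, and take the entrywise minimum of the metrics $U_V^{t_*}$. By Lemma~\ref{lem:dec}, with probability $1-o(1)$ this estimates all entries of $F(X)$ to within $\alpha/2$, where
\[
 \alpha=4\,\Xi\,\lambda_{t_*}\Lambda^{D/k}n^\kappa .
\]
Here $\lambda_{t_*}=\Delta'e^{O(L^{3/4}\ell^3)}$ and $\Lambda^{D/k}=L^{4D/k}(2\Gamma)^D=n^{O(\log\ell/\ell)}$. So $\alpha=\sqrt{h_*}\,n^{O(\log\ell/\ell)}$, and this value does not depend on $\cF$.

An estimate this accurate identifies $X$. By Lemma~\ref{lem:info}, all descriptions together carry information $O(\eps_0R/L)$ about $X$, and the seeds carry none. Fano's inequality gives $\log|\cF'|=O(1+\eps_0R/L)$. Since $R>\alpha/2\ge L^4/\eps_0$, Lemma~\ref{lem:chains} yields $\log|\cF|\le\eps_0R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:mech}. The factors $k$, $\vartheta$, and $\log(2/\eps_0)/\eps$ are all $n^{O(\kappa)}$, and rounding adds at most two to the error.
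\end{proof}

\section{Lower bound}\label{sec:lower}

Notation is reset in this section. Fix $\mathcal M$, $\eps$, and $\eta$ as in Theorem~\ref{thm:lower}, and choose $\xi>0$ with $4+\xi<1/\eta$. For a constant $k$ and large $\nu$, put
\[
 r=\lceil\nu^{1/\xi}\rceil,\qquad m=\lceil26e^{k\eps}\rceil^2r^2,\qquad n=\lceil(4r+4)^{1/\eta}\rceil .
\]
The exponent of $n$ as a power of $\nu$ does not depend on $k$. Suppose that the conclusion of the theorem fails for $c=2^{-k}/1000$. Then, for all large $\nu$, on each graph below $\mathcal M$ has error at most $2^{-k}r/200$ with probability at least $9/10$. We use it to learn $k$-sparse parities in time $O(\nu^C)$, with $C$ independent of $k$.

\paragraph{The graph.}
The \emph{points} are the pairs $(j,y)\in[r]\times[2mr]$. The \emph{lines} are $y=a+bj$ with $a\in[mr]$ and $b\in[m]$. There are $m^2r$ lines and $2mr^2$ points. Each line contains $r$ points, and each point lies on at most $m$ lines.

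A point $p$ has a \emph{key} $s_p\in[\nu]^k$. It also has vertex-disjoint \emph{literal edges}, each with a left and a right end: one for every $(i,j)\in[k]\times[\nu]$, and one dummy. The $k$ edges $(i,s_{p,i})$ have weight zero, and the others have weight one. For each line $\lambda$ through $p$, we will choose a \emph{clause} $C_{\lambda,p}$, a set of literal edges of $p$ that contains the dummy. Let $\chi_{\lambda,p}\in\{0,1\}$ be the least weight in this clause.

For consecutive points $p,p'$ of a line $\lambda$ with slope $b$, join all right ends of $C_{\lambda,p}$ to all left ends of $C_{\lambda,p'}$ by edges of weight $(r+1)b^2$. Join the first clause in the same way to a source vertex $(0,a)$, and the last clause to a target vertex $(r+1,a+b(r+1))$. Now add $B=2(r+1)^2m^2$ to every weight.

So far there are $O(k\nu mr^2)=o(n)$ vertices. Pad with isolated vertices to $n-1$, and add a hub joined to all vertices by edges of weight $(2r+2)B$. All weights are integers at most $n^2$.

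\begin{claim}\label{cl:dist}
The hop diameter is at most $4r+4\le n^\eta$. The distance from the source to the target of a line $\lambda$ is $D_\lambda+\sum_{p\in\lambda}\chi_{\lambda,p}$, where $D_\lambda=(2r+1)B+(r+1)^2b^2$.
\end{claim}
\begin{proof}
All distances are at most $(4r+4)B$ and all weights are at least $B$, which bounds the hop diameter. Following $\lambda$ gives the stated length, which is less than $(2r+2)B$. A shortest path therefore avoids the hub and has at most $2r+1$ edges, so it advances by one layer with every edge. Its $r+1$ slopes sum to $(r+1)b$. Unless they all equal $b$, it pays at least $r+1$ more for them, while the literal edges can save at most $r$. Hence it follows the points of $\lambda$. Two points lie on at most one line, so it uses only the clauses of $\lambda$.
\end{proof}

\paragraph{The clauses.}
Draw the keys uniformly and independently. For each line, draw $\mu_\lambda\in[-1,1]$ uniformly, and draw independent signs $z_{\lambda,p}$ with mean $\mu_\lambda$ for $p\in\lambda$. For each such pair $(\lambda,p)$, draw a fresh \emph{keyed sample}
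\[
 a\in\mathbb F_2^{k\times\nu}\text{ uniform},\qquad y=\sum_ia_{i,s_{p,i}}+e,\qquad\Pr[e=1]=1/4 .
\]
Choose $\sigma\in\mathbb F_2^k$ uniformly subject to $\sum_i\sigma_i=y$ if $z_{\lambda,p}=1$, and subject to $\sum_i\sigma_i=y+1$ otherwise. The clause consists of the dummy and all $(i,j)$ with $a_{i,j}\ne\sigma_i$.

Then $\chi_{\lambda,p}=1$ exactly when $a_{i,s_{p,i}}=\sigma_i$ for every $i$. Given the keys and the signs, this has probability $2^{-k}(1+z_{\lambda,p}/2)$.

Run $\mathcal M$, and let $\widehat d_\lambda$ be its answer for $\lambda$. Let $\widehat\mu_\lambda$ be $2\bigl(2^k(\widehat d_\lambda-D_\lambda)/r-1\bigr)$, clipped to $[-1,1]$. For a uniformly random point $p$, define the \emph{score}
\[
 S=\sum_{\lambda\ni p}\widehat\mu_\lambda\,(z_{\lambda,p}-\mu_\lambda),\qquad |S|\le2m .
\]

\begin{claim}\label{cl:score}
$\E S\ge m/(12r)$.
\end{claim}
\begin{proof}
Given $\mu_\lambda$, the $r$ variables $\chi_{\lambda,p}$ are independent with mean $2^{-k}(1+\mu_\lambda/2)$. Claim~\ref{cl:dist} and the accuracy of $\mathcal M$ give $\E|\widehat\mu_\lambda-\mu_\lambda|\le2/10+1/100+o(1)\le1/4$.

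The estimate depends on $\mu_\lambda$ only through the signs on $\lambda$. So $f(\mu)=\E[\widehat\mu_\lambda\mid\mu_\lambda=\mu]$ is a polynomial, and
\[
 (1-\mu^2)f'(\mu)=\E\Bigl[\widehat\mu_\lambda\sum_{p\in\lambda}(z_{\lambda,p}-\mu)\Bigm|\mu_\lambda=\mu\Bigr].
\]
Integrating by parts shows that the average of the right side is $2\,\E[\mu_\lambda\widehat\mu_\lambda]\ge2/3-1/2=1/6$. Sum over the lines and divide by the number of points.
\end{proof}

Let $S'$ be the score when the key of $p$ is erased before $\mathcal M$ is run, by raising its $k$ cheaper literal edges by one. Let $S''$ be the score when, in addition, the labels $y$ of the keyed samples at $p$ are replaced by independent uniform bits.

\begin{claim}\label{cl:gap}
$\E|S'|\ge2\sqrt m$ and $\E|S''|\le\sqrt m$.
\end{claim}
\begin{proof}
Erasing the key takes $k$ adjacent changes and leaves the graph unchanged. Group privacy gives $\E|S|\le e^{k\eps}\,\E|S'|+2mke^{k\eps}/n$. By Claim~\ref{cl:score} and $n\ge r^4$, we have $\E|S'|\ge e^{-k\eps}m/(13r)\ge2\sqrt m$.

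With uniform labels, the clauses at $p$ are independent of the signs $z_{\lambda,p}$. Given the means and the output of $\mathcal M$, the score $S''$ is then a sum of at most $m$ independent centered terms, each of variance at most one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The experiments for $S'$ and $S''$ use the key of $p$ only through at most $m$ samples. Given a source of samples, we can therefore simulate everything else in time $n^{O(1)}$, drawing the means with $O(\log n)$ bits at negligible cost. By Claim~\ref{cl:gap}, averaging $O(m\log\nu)$ runs distinguishes, with error at most $\nu^{-2}$, between two sources. One supplies keyed samples with a fresh uniform key for each run. The other supplies samples with uniform labels.

Now take an instance of the problem in Assumption~\ref{ass}. Assign its $\nu$ coordinates at random to $k$ groups, and pad each group to size $\nu$ with fresh uniform bits. With probability $k!/k^k$, each group contains one coordinate of the secret. In that case, permuting each group afresh for every run produces the first source.

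To test a coordinate, replace it in every sample by an independent uniform bit. This leaves the distribution unchanged if the coordinate is outside the secret, and it produces the second source otherwise. Testing all coordinates thus recovers the secret. Repeat with $O_k(1)$ random assignments, and check each candidate on $O_k(\log\nu)$ new samples.

The total time is $O(\nu^C)$, where $C$ depends only on $\eta$, $\xi$, and the running time of $\mathcal M$. Choosing $k$ for this $C$ from Assumption~\ref{ass} gives a contradiction.
\end{proof}

\paragraph{AI Disclosure.}
An AI system obtained these results and wrote this text. The proofs have not been machine-checked.

\end{document}
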